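\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Linear connectivity forces half-integral linkages in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A digraph is half-integrally $k$-linked if, for all distinct vertices $x_1,\dots,x_k$, $y_1,\dots,y_k$, it contains a directed path from each $x_i$ to $y_i$, with no vertex on more than two of these paths. In undirected graphs (Bollob\'as and Thomason) and in tournaments (Pokrovskiy), connectivity linear in $k$ even gives disjoint paths. In general digraphs no amount of connectivity gives disjoint paths, by a construction of Thomassen. Edwards, Muzi, and Wollan proved that high enough strong connectivity does force half-integral linkedness, and their bound was recently lowered to a polynomial of large degree. We prove that there is a constant $C$ such that every strongly $Ck$-connected digraph is half-integrally $k$-linked. Neither the linear dependence on $k$ nor the number of paths allowed at a vertex can be reduced.
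\end{abstract}

\section{Introduction}
All digraphs in this paper are finite and have no loops or parallel edges, although two vertices may be joined in both directions. Paths and walks are directed. A digraph is \emph{strongly $k$-connected} if it has more than $k$ vertices and, whenever fewer than $k$ vertices are deleted, each remaining vertex can still reach every other.

In such a digraph Menger's Theorem gives $k$ disjoint paths from any set of $k$ vertices to any other, but it does not say which start is joined to which end. A graph or digraph is called \emph{$k$-linked} when this can be prescribed: for all distinct $x_1,\dots,x_k,y_1,\dots,y_k$ there are disjoint paths joining each $x_i$ to $y_i$. For undirected graphs, prescribing the ends costs only a constant factor in the connectivity.

\begin{theorem}[Bollob\'as and Thomason, \cite{BT}]\label{BT}
A graph of connectivity at least $22k$ is $k$-linked.
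\end{theorem}

Thomas and Wollan \cite{TW} later replaced $22k$ by $10k$. For tournaments, Thomassen \cite{Th84} showed that strong connectivity $O(k!)$ is enough. K\"uhn, Lapinskas, Osthus, and Patel \cite{KLOP} lowered this to $O(k\log k)$, and Pokrovskiy obtained the linear bound which they had conjectured.

\begin{theorem}[Pokrovskiy, \cite{Pok}]\label{Pok}
A tournament of strong connectivity at least $452k$ is $k$-linked.
\end{theorem}

See \cite{GPS,ZY} for sharper results on tournaments of large minimum out-degree. It is natural to ask what becomes of Theorems~\ref{BT} and~\ref{Pok} in arbitrary digraphs. The literal extension fails, since Thomassen \cite{Th91} proved that no value of the strong connectivity makes every digraph $2$-linked. The paths must therefore be allowed to overlap. A family of paths has \emph{congestion} at most $c$ if no vertex lies on more than $c$ of them. Let $f(k,c)$ be the least strong connectivity which guarantees, for all distinct $x_1,\dots,x_k,y_1,\dots,y_k$, a family of paths of congestion at most $c$ joining each $x_i$ to $y_i$. A digraph in which such paths always exist with $c=2$ is \emph{half-integrally $k$-linked}.

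Edwards, Muzi, and Wollan \cite{EMW} proved that $f(k,2)$ is finite. They route the paths through a bramble of congestion two, a structure which comes from the theory of directed treewidth and the Directed Grid Theorem \cite{KK}. Campos, Costa, Lopes, and Sau \cite{CCLS} showed that such a bramble of size $4k^2+2k-2$ suffices in a strongly $k$-connected digraph. Building on work of Masa\v{r}\'ik, Pilipczuk, Rz\c{a}\.zewski, and Sorge \cite{MPRS}, Lopes and Sau \cite{LS} bounded $f(k,8)$ by a polynomial. A polynomial bound for congestion two was found very recently.

\begin{theorem}[Campos, Lopes, Nogueira, and Sau, \cite{CLNS}]
The function $f(k,2)$ is bounded by a polynomial in $k$.
\end{theorem}

Their brambles of size $t$ are obtained from directed treewidth $O(t^{96}\log^{23}t)$, which together with \cite{CCLS} gives $f(k,2)=O(k^{192}\log^{23}k)$. Our main result determines the order of $f(k,2)$.

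\begin{theorem}\label{Main}
There is a constant $C$ such that, for all $k$, every strongly $Ck$-connected digraph is half-integrally $k$-linked.
\end{theorem}

This gives the order of $f(k,c)$ for every larger congestion as well.

\begin{corollary}
For all $2\le c\le k$ we have $k/c\le f(k,c)\le 4Ck/c$.
\end{corollary}

For the upper bound, divide the pairs into $\lfloor c/2\rfloor$ groups of size at most $4k/c$ and apply Theorem~\ref{Main} to each group. For the lower bound, take two large complete digraphs sharing $\lceil k/c\rceil-1$ vertices, and let the shared vertices separate all the $x_i$ from all the $y_i$.

The prescribed vertices may also be repeated.

\begin{corollary}\label{Repeated}
Let $(x_1,y_1),\dots,(x_k,y_k)$ be any pairs of vertices with $x_i\ne y_i$ in a strongly $(C+2)k$-connected digraph. Then there are paths joining each $x_i$ to $y_i$ such that no prescribed vertex is an internal vertex of a path, and every other vertex is on at most two paths.
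\end{corollary}

To see this, choose $2k$ distinct new vertices, namely an out-neighbour of each $x_i$ and an in-neighbour of each $y_i$. Then delete the prescribed vertices and apply Theorem~\ref{Main} to the new ones. In particular, strong connectivity $O(t^2)$ forces a half-integral subdivision of the complete digraph on any $t$ given vertices. Edwards, Muzi, and Wollan \cite{EMW} showed that, for each $\varepsilon<1$, the half-integral linkage problem with $k$ part of the input is NP-complete in strongly $\varepsilon k$-connected digraphs. By Corollary~\ref{Repeated}, once the connectivity is larger by a constant factor every instance has a solution.

Our proof uses neither brambles nor directed treewidth. Its broad plan is the one followed in \cite{Pok} and \cite{EMW}: find a structure in which paths can be permuted, and connect the prescribed vertices to it. Our structure, which we call a \emph{switch}, is a family of random walks which rarely collide. It is found using the Green function of a suitable Markov chain and the classical maximum principle. The plan produces three families of disjoint paths, leading into, through, and out of the switch, and so at first it only gives congestion three. The first and last families may be very long, and we cannot make them avoid each other or the switch. Instead we confine their \emph{intersections} to a set which the switch can avoid. Two ingredients of this step are familiar from work on the Directed Grid Theorem \cite{KK}: a family of paths leading from the end of a structure back to its beginning, and the use of Menger's Theorem to turn many paths of bounded congestion into fewer disjoint ones.

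The constant given by our proof is very large, and we have not tried to optimize it.

\begin{problem}
Is every strongly $2k$-connected digraph half-integrally $k$-linked?
\end{problem}

\section{Proof of Theorem~\ref{Main}}
A \emph{walk} of length $\ell$ is a sequence $v_0,\dots,v_\ell$ of vertices, possibly with repetitions, in which each $v_{i-1}v_i$ is an edge. Its \emph{interior} is the set $\{v_1,\dots,v_{\ell-1}\}$. A walk can be shortened to a path with the same ends, so it will be enough to construct walks.

We use Menger's Theorem in the following form. For vertex sets $A$ and $B$, either there are $k$ disjoint paths from $A$ to $B$, or some set of fewer than $k$ vertices meets every path from $A$ to $B$. The first alternative holds if the digraph is strongly $k$-connected and $|A|,|B|\ge k$.

For a random set of vertices $X$, define its \emph{norm} by
$$\|X\|=\Big(\sum_v \Prob(v\in X)^2\Big)^{1/2}.$$
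The triangle inequality gives $\|X\cup Y\|\le\|X\|+\|Y\|$, and also shows that a mixture of random sets of norm at most $\theta$ has norm at most $\theta$. Conditioning on an event of probability at least $1/2$ at most doubles the norm. A fixed set $S$ has norm $\sqrt{|S|}$. If $X$ and $Y$ are independent, then by the Cauchy--Schwarz inequality
\begin{equation}\label{Collision}
\Prob(X\cap Y\neq\emptyset)\le\sum_v\Prob(v\in X)\Prob(v\in Y)\le\|X\|\,\|Y\|.
\end{equation}

Random sets of small norm can be made disjoint by the Local Lemma. This way of selecting paths is standard; see for example \cite{BFU,RW}.

\begin{lemma}\label{Disjoint}
Let $X_1,\dots,X_m$ be random sets of norm at most $\theta$, where $6m\theta^2\le1$. Then there are pairwise disjoint sets $S_1,\dots,S_m$ with $\Prob(X_i=S_i)>0$ for all $i$.
\end{lemma}
\begin{proof}
The Local Lemma (see \cite[Chapter 5]{AS}) says that if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $\Delta$ of the others, and $ep(\Delta+1)\le1$, then with positive probability none of them occurs. Sample the $X_i$ independently and consider the events $X_i\cap X_j\ne\emptyset$ for $i<j$. By (\ref{Collision}) we may take $p=\theta^2$ and $\Delta=2m-1$.
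\end{proof}

A \emph{weighting} of a digraph $D$ is a non-negative matrix $M$ indexed by $V(D)$, such that all row sums are less than $1$ and $M(x,y)=0$ whenever $xy$ is not an edge. It describes a Markov chain which moves from $x$ to $y$ with probability $M(x,y)$, and stops with the remaining probability. The \emph{weight} of a walk is the product of the entries of $M$ along it. The \emph{Green function} of $M$ is
$$G=G_M=M+M^2+M^3+\cdots,$$
so that $G(x,y)$ is the total weight of the walks of positive length from $x$ to $y$. The next lemma finds a Green function which has a large row but no large entry.

\begin{lemma}\label{Weighting}
Let $D$ have minimum out-degree at least $d\ge1$, and let $\gamma>0$. Then $D$ has a weighting whose Green function satisfies
$$\max_{x,y}G(x,y)\le\gamma\qquad\text{and}\qquad\max_x\sum_yG(x,y)^2=d\gamma^2/8.$$
\end{lemma}
\begin{proof}
Choose $\lambda\in(0,1)$ with $\lambda/(1-\lambda)>\gamma|V(D)|$. The weightings with all row sums at most $\lambda$ form a compact convex set $\mathcal K$, on which $M\mapsto G_M$ is continuous. Fix a continuous function $\phi:[0,\infty)\to[0,1]$ which is $1$ on $[0,\gamma/2]$ and $0$ on $[\gamma,\infty)$. For $M\in\mathcal K$ define $M'\in\mathcal K$ by setting, for each edge $xy$,
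$$M'(x,y)=\frac{\lambda\,\phi(G_M(x,y))}{\max\{d/2,\,s_x\}},\qquad\text{where}\quad s_x=\sum_{z\in N^+(x)}\phi(G_M(x,z)).$$
The map $M\mapsto M'$ is continuous, so by Brouwer's Fixed Point Theorem there is an $M\in\mathcal K$ with $M'=M$. Let $G=G_M$.

Let $G(x,y)$ be a largest entry of $G$. If it exceeds $\gamma$, then $M(x,y)=M'(x,y)=0$, and the identity $G=M+MG$ gives $G(x,y)\le\lambda G(x,y)$, a contradiction. So all entries of $G$ are at most $\gamma$.

If $s_x\ge d/2$ for all $x$, then every row of $M$ sums to $\lambda$. Every row of $G$ then sums to $\lambda/(1-\lambda)>\gamma|V(D)|$, which is impossible. Hence $s_x<d/2$ for some $x$. This vertex has at least $d/2$ out-neighbours $y$ with $G(x,y)>\gamma/2$, and so $\sum_yG(x,y)^2\ge d\gamma^2/8$.

As $\tau$ goes from $1$ down to $0$, the entries of $G_{\tau M}$ decrease continuously to $0$. Therefore $\tau M$ is the required weighting for some $\tau\in(0,1]$.
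\end{proof}

The following structure is where the paths will be permuted.

\begin{definition}
An $(N,\theta)$-switch consists of distinct vertices $a_1,\dots,a_N,b_1,\dots,b_N$ together with a random vertex $z$ and random objects $U_1,\dots,U_N,W_1,\dots,W_N$, all on one probability space, with the following properties.
\begin{itemize}
\item[(i)] Each $U_i$ is either absent or is a walk of positive length from $a_i$ to $z$. Each $W_i$ is either absent or is a walk of positive length from $z$ to $b_i$.
\item[(ii)] Each $U_i$ and each $W_i$ is absent with probability at most $1/20$.
\item[(iii)] Let $U_i^*$ consist of $z$ and the interior of $U_i$, with $U_i^*=\emptyset$ if $U_i$ is absent, and define $W_i^*$ in the same way. Then $\|U_i^*\|\le\theta$ and $\|W_i^*\|\le\theta$.
\end{itemize}
\end{definition}

\begin{lemma}\label{Switch}
There is an integer $c_0$ such that, whenever $d\ge c_0N$, every digraph of minimum out-degree at least $d$ contains an $(N,\sqrt{c_0/d})$-switch.
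\end{lemma}
\begin{proof}
Set
$$\alpha=\frac1{320},\qquad\beta=\frac{\alpha}{640},\qquad c_0=\frac{512}{\beta^3},\qquad\gamma=\frac{32}{\beta d},\qquad\Lambda=\frac{d\gamma^2}{8}=\frac{128}{\beta^2d},$$
and note that $\gamma/\Lambda=\beta/4$. Take the weighting from Lemma~\ref{Weighting}, and write $g_u$ for the row of $G$ indexed by $u$. We have $\|g_u\|_2^2\le\Lambda$ for all $u$, with equality for some vertex $o$. Put $g=g_o$. Then $\mu(y)=g(y)^2/\Lambda$ is a probability measure on the vertices, and $\mu(y)\le\gamma^2/\Lambda=8/d$ for all $y$.

Call an ordered pair $(u,y)$ \emph{well joined} if $G(u,y)>0$ and
$$\sum_vG(u,v)^2G(v,y)^2\le\frac{\Lambda}{\beta}\,G(u,y)^2.$$
For such a pair, the \emph{bridge} from $u$ to $y$ is a random walk of positive length from $u$ to $y$, chosen with probability proportional to its weight. A vertex $v$ lies in its interior with probability at most $G(u,v)G(v,y)/G(u,y)$. So the interior of the bridge has norm at most $\sqrt{\Lambda/\beta}$.

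For $\delta\in\{\alpha,\beta\}$ let $A_\delta=\{u:\|g_u-g\|_2^2\le\delta\Lambda\}$. We first show that
\begin{equation}\label{Joined}
\mu\{y:(u,y)\text{ is not well joined}\}\le8\delta\qquad\text{for all }u\in A_\delta.
\end{equation}
A vertex $y$ with $g_u(y)<g(y)/2$ satisfies $g(y)^2\le4(g(y)-g_u(y))^2$, so these vertices have total measure at most $4\delta$. If $g_u(y)\ge g(y)/2>0$ and $(u,y)$ is not well joined, then
$$\sum_vG(u,v)^2G(v,y)^2>\frac{\Lambda}{4\beta}\,g(y)^2=\frac{\Lambda^2}{4\beta}\,\mu(y).$$
The sum of the left-hand side over all $y$ is $\sum_vG(u,v)^2\|g_v\|_2^2\le\Lambda^2$. So the vertices of this second kind have total measure at most $4\beta\le4\delta$, which proves (\ref{Joined}).

Next we show that
\begin{equation}\label{Mass}
\mu(A_\delta)\ge\delta/4.
\end{equation}
Let $Y$ be the complement of $A_\delta$. For $u\in Y$, let $p(u)$ be the probability that the chain started at $o$ visits $Y$ at a positive time, and that the first such visit is to $u$. Then $\sum_{u\in Y}p(u)\le1$. Splitting walks at this visit gives
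$$g(y)=p(y)+\sum_{u\in Y}p(u)g_u(y)\qquad\text{for all }y\in Y.$$
Multiply by $g(y)$ and sum over $y\in Y$. Each $u\in Y$ has
$$2\langle g_u,g\rangle=\|g_u\|_2^2+\|g\|_2^2-\|g_u-g\|_2^2\le(2-\delta)\Lambda,$$
so we obtain
$$\Lambda\,\mu(Y)\le\gamma+\sum_{u\in Y}p(u)\langle g_u,g\rangle\le\gamma+(1-\delta/2)\Lambda.$$
Thus $\mu(A_\delta)\ge\delta/2-\beta/4\ge\delta/4$, which proves (\ref{Mass}).

Let $z$ be distributed according to $\mu$ conditioned on $A_\alpha$. By (\ref{Joined}) and (\ref{Mass}), for each $a\in A_\beta$ the pair $(a,z)$ fails to be well joined with probability at most $8\beta/(\alpha/4)=1/20$. Let $B$ be the set of vertices $b$ for which $(z,b)$ fails to be well joined with probability at most $1/20$. By (\ref{Joined}), the $\mu$-average of this probability over all $b$ is at most $8\alpha=1/40$. Hence $\mu(B)\ge1/2$ by Markov's inequality.

Since every vertex has measure at most $8/d$, we have $|A_\beta|\ge\beta d/32\ge N$ and $|B|\ge d/16\ge2N$. Choose $2N$ distinct vertices $a_1,\dots,a_N\in A_\beta$ and $b_1,\dots,b_N\in B$. Given $z$, let $U_i$ be the bridge from $a_i$ to $z$ and $W_i$ the bridge from $z$ to $b_i$, declaring a walk absent when its pair is not well joined. Then (i) and (ii) hold. By (\ref{Mass}), $z$ takes each value with probability at most $32/(\alpha d)$, so $\|\{z\}\|^2\le32/(\alpha d)$. Therefore each $U_i^*$ and $W_i^*$ has norm at most
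$$\sqrt{\Lambda/\beta}+\sqrt{32/(\alpha d)}\le2\sqrt{128/(\beta^3d)}=\sqrt{c_0/d}.\qedhere$$
\end{proof}

For the next three lemmas, fix a digraph containing an $(N,\theta)$-switch with $\theta=10^{-4}/\sqrt N$. We need to measure how much a set of vertices obstructs the switch. Choose $i,j\in[N]$ uniformly, independently of each other and of the switch. If $U_i$ and $W_j$ are both present, let $R$ be their concatenation. This is a walk from $a_i$ to $b_j$ with interior $U_i^*\cup W_j^*$, and we write $V(R)$ for its vertex set, ends included. If either walk is absent, put $V(R)=\emptyset$. A \emph{route} is a walk which occurs as $R$ with positive probability. The \emph{cost} of a vertex set $Z$ is
$$\pi(Z)=\Prob(V(R)\cap Z\neq\emptyset).$$
Cost is monotone and subadditive. We have $\|V(R)\|\le2/\sqrt N+2\theta\le3/\sqrt N$. So by (\ref{Collision}), every random set $X$ satisfies
\begin{equation}\label{Cost}
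\mathbb E\,\pi(X)\le3\|X\|/\sqrt N.
\end{equation}

Most of the switch survives the deletion of a set of small cost.

\begin{lemma}\label{Survive}
Suppose that $\pi(Z)\le1/80$. Then all but at most $N/4$ indices in $[N]$ can be declared \emph{good} so that the following holds. For any $k\le N$ pairs $(i_1,j_1),\dots,(i_k,j_k)$ of good indices, there are walks from $a_{i_t}$ to $b_{j_t}$, for $t=1,\dots,k$, whose interiors are disjoint from each other and from $Z$.
\end{lemma}
\begin{proof}
Call $i$ good if each of $U_i^*$ and $W_i^*$ meets $Z$ with probability at most $1/5$. Suppose that $U_i^*$ meets $Z$ with probability more than $1/5$. Then, given that $i$ is the first index chosen for $R$, the set $V(R)$ meets $Z$ with probability more than $1/5-1/20>1/10$. So there are at most $10N\pi(Z)\le N/8$ such indices. The same count applies to the sets $W_i^*$, and hence at most $N/4$ indices are not good.

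For good $i$ and $j$, the event that $U_i$ and $W_j$ are present and $U_i^*\cup W_j^*$ avoids $Z$ has probability at least $1-2/20-2/5=1/2$. Conditioning on it gives a random walk from $a_i$ to $b_j$ whose interior avoids $Z$ and has norm at most $4\theta$. Since $6k(4\theta)^2\le1$, Lemma~\ref{Disjoint} gives the required walks.
\end{proof}

The next lemma joins many pairs of indices, good or not, at small cost.

\begin{lemma}\label{Links}
Given at most $3N$ pairs $(i,j)\in[N]^2$, we can choose a walk from $a_i$ to $b_j$ for each pair so that the interiors are pairwise disjoint and their union has cost at most $0.006$.
\end{lemma}
\begin{proof}
Fix a pair $(i,j)$ and let $X=U_i^*\cup W_j^*$. By (\ref{Cost}) we have $\mathbb E\,\pi(X)\le0.0006/N$. By Markov's inequality, with probability at least $1-0.1-0.3>1/2$ both walks are present and $\pi(X)\le0.002/N$. Conditioning on this event gives a random walk from $a_i$ to $b_j$ whose interior has norm at most $4\theta$ and always has cost at most $0.002/N$. Since $6\cdot3N(4\theta)^2\le1$, Lemma~\ref{Disjoint} lets us choose these walks with disjoint interiors. Their total cost is at most $3N\cdot0.002/N=0.006$.
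\end{proof}

Paths supplied by Menger's Theorem may have large cost. The following lemma repairs this by leaving each path at the first opportunity and continuing along a route.

\begin{lemma}\label{Access}
Suppose that the digraph is strongly $q$-connected and $N\ge10^8q$. Let $S^+$ and $S^-$ be sets of $q$ vertices. Then there are $q$ \emph{entry walks}, one starting at each vertex of $S^+$, and $q$ \emph{exit walks}, one ending at each vertex of $S^-$, with the following properties.
\begin{itemize}
\item[(i)] Each walk has an index $j\in[N]$, and the $2q$ indices are distinct. An entry walk of index $j$ ends at $b_j$, and an exit walk of index $j$ starts at $a_j$.
\item[(ii)] Every vertex is on at most two entry walks and at most two exit walks.
\item[(iii)] The set of all vertices on these walks has cost at most $0.006$.
\end{itemize}
\end{lemma}
\begin{proof}
Call a route \emph{expensive} if its vertex set has cost more than $3000/N$. By (\ref{Cost}) we have $\mathbb E\,\pi(V(R))\le9/N$, so $R$ is an expensive route with probability at most $0.003$.

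By Menger's Theorem there are $q$ disjoint paths from $S^+$ to $\{b_1,\dots,b_q\}$, and there are $q$ disjoint paths from $\{a_{q+1},\dots,a_{2q}\}$ to $S^-$. We process these $2q$ paths one at a time, while enlarging a set $F$ which initially equals $\{a_j,b_j:j\le2q\}$. At any moment, a route is \emph{available} if it is not expensive and has no vertex in $F$.

Let $P$ be the next path. If $P$ meets no available route, keep it unchanged as an entry or exit walk, with the index in $[2q]$ given by its end or its start respectively. Otherwise proceed as follows.
\begin{itemize}
\item If $P$ belongs to the first family, let $v$ be its first vertex lying on an available route, and select such a route through $v$. The entry walk follows $P$ up to $v$, and then follows the route to its end $b_j$.
\item If $P$ belongs to the second family, let $v$ be its last vertex lying on an available route, and select such a route through $v$. The exit walk follows the route from its start $a_j$ to $v$, and then follows $P$.
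\end{itemize}
In both cases give the walk index $j$, and add $a_j$, $b_j$, and all vertices of the selected route to $F$.

An index obtained from a selected route is larger than $2q$ and differs from all earlier indices, because the route avoided $F$. This gives (i). The selected routes are pairwise disjoint, and so are the paths within each of the two families. This gives (ii).

Now consider the final set $F$. It is the union of at most $2q$ routes which are not expensive and at most $8q$ further vertices. Applying (\ref{Cost}) to the latter, we get
$$\pi(F)\le2q\cdot3000/N+3\sqrt{8q/N}<0.003.$$
A route which is not expensive and avoids $F$ was available at every step. It therefore avoids the unchanged paths, and by the choice of $v$ it avoids the retained part of every other path, except possibly for $v$. The remaining vertices of our walks, including each $v$, lie in $F$. So every route meeting an entry or exit walk is expensive or meets $F$, and (iii) follows.
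\end{proof}

The indices produced by Lemma~\ref{Access} need not be good. We will move from them to good indices along the edges of an expander.

\begin{theorem}[see Bollob\'as, \cite{Bol}]\label{Expander}
There are $h>0$ and a positive integer $n_0$ such that, for every even $n\ge n_0$, there is a $3$-regular graph on $n$ vertices in which every set $J$ of at most $n/2$ vertices sends at least $h|J|$ edges to its complement.
\end{theorem}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $c_0$, $h$, and $n_0$ be as in Lemma~\ref{Switch} and Theorem~\ref{Expander}. Set
$$r=\lceil4+6/h\rceil,\qquad N=10^8n_0rk,\qquad d=10^8c_0N,\qquad C=10^{16}c_0n_0r+2,$$
so that $Ck=d+2k$. Let $D$ be strongly $Ck$-connected, and let $X=\{x_1,\dots,x_k\}$ and $Y=\{y_1,\dots,y_k\}$ be disjoint sets of $k$ vertices.

The digraph $D'=D-(X\cup Y)$ is strongly $d$-connected, so it has minimum out-degree at least $d$. By Lemma~\ref{Switch} it contains an $(N,10^{-4}/\sqrt N)$-switch. By Menger's Theorem, $D'$ contains disjoint paths $L_1,\dots,L_N$ from $\{b_1,\dots,b_N\}$ to $\{a_1,\dots,a_N\}$. Renumber these paths and the pairs $(b_j,W_j)$ so that $L_j$ goes from $b_j$ to $a_j$. We make no claim about the cost of the paths $L_j$.

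Every vertex of $X\cup Y$ has at least $d$ out-neighbours and at least $d$ in-neighbours in $D'$. So we can choose $2rk$ distinct vertices of $D'$, consisting of $r$ out-neighbours of each $x_t$ and $r$ in-neighbours of each $y_t$. Let $S^+$ be the set of chosen out-neighbours and $S^-$ the set of chosen in-neighbours. Apply Lemma~\ref{Access} in $D'$, with $q=rk$, to obtain entry and exit walks.

As their indices are distinct, we can partition $[N]$ into sets $I^+$ and $I^-$ of size $N/2$ so that the entry walks have indices in $I^+$ and the exit walks have indices in $I^-$. Place graphs $\Gamma^+$ on $I^+$ and $\Gamma^-$ on $I^-$ as in Theorem~\ref{Expander}. There are $3N$ ordered pairs $(i,j)$ such that $ij$ is an edge of one of these graphs. Apply Lemma~\ref{Links} in $D'$ to these pairs, and call the resulting walks \emph{links}.

Let $Z$ consist of all vertices of the entry and exit walks, together with the interiors of the links. Then $\pi(Z)\le0.012<1/80$, so Lemma~\ref{Survive} provides a set of good indices. Define
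$$V^+=X\cup Z\cup\bigcup_{j\in I^+}V(L_j),\qquad V^-=Y\cup Z\cup\bigcup_{j\in I^-}V(L_j).$$
Since the paths $L_j$ are disjoint and lie in $D'$, we have
\begin{equation}\label{Overlap}
V^+\cap V^-=Z.
\end{equation}

We claim that $D[V^+]$ contains $k$ disjoint paths from $X$ to $\{a_j:j\in I^+\text{ is good}\}$. If not, then some set $S\subseteq V^+$ with $|S|<k$ meets all such paths. Let $s=|S\setminus X|$, and notice that $|X\setminus S|\ge s+1$. Call $j\in I^+$ \emph{blocked} if $S$ meets $L_j$ or the interior of a link starting at $a_j$. A vertex of $D'$ lies on at most one path $L_j$ and in the interior of at most one link, so at most $2s$ indices are blocked. Let $J$ be the set of unblocked $j\in I^+$ for which $b_j$ can be reached from $X\setminus S$ in $D[V^+]-S$.

At least $r(s+1)$ entry walks start at out-neighbours of $X\setminus S$. At most $2s$ of them meet $S$, and at most $2s$ of them have a blocked index. The indices of the others belong to $J$, and so
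$$|J|\ge r(s+1)-4s>6s/h.$$
For each $j\in J$ we can continue along $L_j$ from $b_j$ to $a_j$ without meeting $S$. Hence $J$ contains no good index, which gives $|J|\le N/4=|I^+|/2$. It follows that at least $h|J|>6s$ edges of $\Gamma^+$ leave $J$.

On the other hand, suppose that $i\in J$ and that $j$ is an unblocked neighbour of $i$ in $\Gamma^+$. Then $L_i$, followed by the link from $a_i$ to $b_j$, is a walk from $b_i$ to $b_j$ in $D[V^+]-S$, and so $j\in J$. Thus every edge leaving $J$ ends at a blocked index, and there are at most $3\cdot2s=6s$ such edges. This contradiction proves the claim.

In the same way, $D[V^-]$ contains $k$ disjoint paths from $\{b_j:j\in I^-\text{ is good}\}$ to $Y$. Here we call $j\in I^-$ blocked if the separating set $S$ meets $L_j$ or the interior of a link ending at $b_j$, and we let $J$ be the set of unblocked $j\in I^-$ for which $a_j$ can reach $Y\setminus S$ in $D[V^-]-S$. The counting is unchanged, with exit walks in place of entry walks.

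We therefore have disjoint paths $P_1,\dots,P_k$ in $D[V^+]$, disjoint paths $Q_1,\dots,Q_k$ in $D[V^-]$, and good indices $i_t$ and $j_t$, such that $P_t$ goes from $x_t$ to $a_{i_t}$ and $Q_t$ goes from $b_{j_t}$ to $y_t$. By Lemma~\ref{Survive}, there are walks $R_t$ from $a_{i_t}$ to $b_{j_t}$ whose interiors are disjoint from each other and from $Z$.

For each $t$, the concatenation of $P_t$, $R_t$, and $Q_t$ is a walk from $x_t$ to $y_t$. Any vertex of $D$ lies on at most one of the paths $P_t$, on at most one of the paths $Q_t$, and in the interior of at most one of the walks $R_t$. If the first two both happen, then the vertex is in $Z$ by (\ref{Overlap}), so the third does not. Hence no vertex is on more than two of the $k$ concatenated walks. Shortening them to paths completes the proof.
\end{proof}

\end{document}
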